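\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{tab}[equation]{Table}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Zp}{\hat{\mathbb Z}_p}
\newcommand{\vp}{v_1^{-1}\pi}
\newcommand{\cP}{\mathcal P}
\newcommand{\hexp}{\operatorname{hexp}}

\begin{document}
\title[Exponents of $p$-compact groups]{$H$-space exponents and $v_1$-periodic homotopy of $p$-compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For odd $p$, we find the least power map which is null homotopic on some iterated loop space of a $p$-compact group, excluding only factors $E_7$ and $E_8$ at $p=3$. It is always the one predicted by $v_1$-periodic homotopy theory. For $SU(n)$ it has degree $p^{n-1+\nu_p((n-1)!)}$, which lowers the upper bound for the homotopy exponent from quadratic to linear in $n$. We also express the $v_1$-periodic homotopy groups of all the sporadic exotic $p$-compact groups, $p$ odd, by one formula in their degrees.
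\end{abstract}
\maketitle

\section{Introduction}\label{intro}
For odd primes $p$, the $p$-compact groups were classified in \cite{AGMV}. In \cite{D}, Davis described their homotopy types and completed the calculation of their $v_1$-periodic homotopy groups. These groups see only the part of homotopy theory which $K$-theory detects, so what they say about torsion in general is a lower bound. Here we show that $v_1$-periodic homotopy theory also gives the upper bound, and that this bound is exact once coefficients are allowed.

Spaces are completed at $p$, which is odd except in Proposition \ref{two}, and $\nu(-)$ is the $p$-adic valuation. A $p$-compact group is a loop space $X=\Omega BX$ with finite mod $p$ cohomology and $p$-complete classifying space. Its \emph{degrees} are those of the basic invariants of its Weyl group. Since $\Omega^2X$ depends only on the universal cover, we take $X$ to be simply connected and noncontractible.

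The \emph{homotopy exponent} $\exp_p(X)$ is the largest $e$ such that $\pi_*(X)$ has an element of order $p^e$. The eventual \emph{$H$-space exponent} $\hexp(X)$ is the least $e$ such that, for some $N$, the $p^e$th power map of $\Omega^NX$ is null homotopic. Equivalently, $p^e$ annihilates $[\Sigma^NA,X]$ for every pointed complex $A$. The theorem of Cohen, Moore, and Neisendorfer (\cite{CMN}, \cite{Ne}) gives $\hexp(S^{2n+1})\le n$, which is sharp.

The groups $\vp_*(X)$ are the homotopy groups of a spectrum $\Phi X$, which Bousfield (\cite{Bo}) described in terms of the module of indecomposables $M(X)=QK^1(X;\Zp)$. Let $p^{\kappa(X)}$ be the exponent of the finite group $M(X)/\psi^pM(X)$.

\begin{thm}\label{main}
Let $p$ be odd, and let $X$ be a simply connected $p$-compact group with largest degree $d$. If $p=3$, assume that $X$ has no factor $E_7$ or $E_8$. Then
$$\hexp(X)=\kappa(X).$$
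The $p^{\kappa(X)}$th power map is already null on $\Omega^{2d}X$, and $p^{\kappa(X)}$ is the order of the identity map of $\Phi X$. If $X$ is irreducible, then
$$\kappa(X)=\begin{cases}
d-1+\nu((d-1)!)&\text{in case (1) below,}\\
d+c-2&\text{in case (2) below,}\\
12&\text{for $(F_4)_3$ and $(E_6)_3$,}\\
31&\text{for $(E_8)_5$,}
\end{cases}$$
where $c$ is the number of distinct degrees congruent to $d$ mod $(p-1)$.
\end{thm}

\begin{cor}\label{SUcor}
For every odd prime $p$ and every $n$,
$$\exp_p(SU(n))\le n-1+\nu((n-1)!).$$
\end{cor}

The closest earlier results concern $SU(n)$. Fisher (\cite{Fi}) proved Bousfield's conjecture that $\Phi SU(n)$ has exponent $n-1+\nu((n-1)!)$, which is the lower bound in Theorem \ref{main} for this group. Davis and Theriault (\cite{DT}) proved Corollary \ref{SUcor} for $n<p^2+p$. For larger $n$ their bound is
$$n+p-3+\binom{\lfloor\frac{n-2}{p-1}\rfloor-p+2}{2},$$
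and we know of no earlier bound that is less than quadratic in $n$. Davis and Sun (\cite{DS}) showed that $\exp_p(SU(n))\ge n-1+\nu(\lfloor n/p\rfloor!)$, so the true growth is linear. For example, the range for $\exp_3(SU(100))$ narrows from $[114,1228]$ to $[114,147]$.

By \cite{AGMV}, $X$ is a product of irreducible simply connected factors. Both $\hexp$ and $\kappa$ of a product are the maximum over its factors, so it suffices to treat irreducible $X$. As in \cite{D}, $X(m,r,n)$ denotes a member of infinite family 2, and $X_n$ has Shephard--Todd number $n$. There are three cases.
\begin{enumerate}
\item $SU(n)$, the Sullivan spheres, and $X(m,r,n)$ with $m|(p-1)$. These include $Sp(n)$ and $\operatorname{Spin}(n)$. We place $(E_7)_5$ here too.
\item All other irreducible $X$ with torsion-free homology. Among them are the modular cases $(X_{12})_3$, $(X_{29})_5$, $(X_{31})_5$, and $(X_{34})_7$.
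\item $(F_4)_3$, $(E_6)_3$, and $(E_8)_5$, which have torsion in their homology.
\end{enumerate}

Section \ref{lowsec} gives the inequality $\hexp\ge\kappa$. The cases are then handled as follows.
\begin{enumerate}
\item Section \ref{infsec} contains the main new argument. Adding one sphere at a time, as in \cite{DT}, incurs a loss at each step. We separate the spheres by Lagrange interpolation in an unstable Adams operation, so that the losses do not accumulate. The use of eigenvalues mod $p$ of these operations to split loop spaces goes back to Wilkerson (\cite{Wi}).
\item In Section \ref{indsec}, the upper bound comes from an argument of Theriault (\cite{Th1}). We prove that it is sharp by observing that the relevant Adams modules are cyclic. The same observation yields Theorem \ref{v1}, a formula for $\vp_*(X)$ which replaces the separate matrix reductions in \cite{D} and corrects one of the answers stated there.
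\item Theriault (\cite{Th1}, \cite{Th2}) obtained $12$ and $31$ as upper bounds for $\exp_p$. In Section \ref{torsec} we use the fibrations from those papers to show that these are the exact values of $\hexp$.
\end{enumerate}

For $(E_7)_3$ and $(E_8)_3$ we obtain only $\hexp\ge\kappa$. We also do not determine $\exp_p(X)$ itself, since the individual groups $\vp_i(X)$ often have exponent less than $p^{\kappa(X)}$; see Table \ref{modtbl}.

\section{Lower bounds from $K$-theory}\label{lowsec}
Fix a positive integer $k$ which generates $(\Z/p^2)^\times$. Then
\begin{equation}\label{val}
\nu(k^a-k^b)=\begin{cases}1+\nu(a-b)&a\equiv b\ (p-1)\\0&\text{otherwise.}\end{cases}
\end{equation}
The ring $K^*(X;\Zp)$ is an exterior algebra on primitive classes, which span a free $\Zp$-module isomorphic to $M=M(X)$. The space $M\otimes\Q$ has a basis of eigenvectors, one for each degree. The eigenvector for the degree $n+1$ has \emph{weight} $n$, meaning that each $\psi^j$ multiplies it by $j^n$. If $Y$ is a retract of $X$, then $M(Y)$ is a summand of $M(X)$ as an Adams module, and we define $\kappa(Y)$ as before. We use the following theorem, on which \cite{D} is also based.

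\begin{thm}[{\cite[8.1, 8.5]{Bo}}]\label{Bous}
There is an isomorphism $K^1(\Phi X;\Zp)\approx M/\psi^pM$. The groups $\vp_{2t}(X)$ and $\vp_{2t-1}(X)$ are Pontrjagin dual, respectively, to the cokernel and the kernel of $\psi^k-k^t$ on $M/\psi^pM$.
\end{thm}

The functor $\Phi$ preserves products and commutes with looping. If the $p^e$th power map of some $\Omega^NX$ is null, it follows that $p^e$ annihilates the identity of $\Phi X$, and hence annihilates $M/\psi^pM$. Writing $p^{\phi}$ for the order of the identity of $\Phi X$, we have
\begin{equation}\label{lower}
\kappa(X)\le\phi\le\hexp(X).
\end{equation}
Thus, if $e$ is the value asserted in Theorem \ref{main}, it remains to show that $\kappa(X)\ge e$ and that $p^e$ annihilates $[\Sigma^{2d}A,X]$ for all $A$.

Let $\epsilon_n$ be the projection of $M\otimes\Q$ onto its part of weight $n$, and let $\delta_n$ be the least integer with $p^{\delta_n}\epsilon_nM\subset M$.

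\begin{lem}\label{delta}
If the maximum of $n+\delta_n$ is attained at only one weight $n$, then $M/\psi^pM$ has exponent $p^{n+\delta_n}$.
\end{lem}
\begin{proof}
The exponent is the least $p^e$ for which $p^e(\psi^p)^{-1}$ preserves $M$. We have $(\psi^p)^{-1}=\sum p^{-n}\epsilon_n$, and one term of this sum has a larger denominator than all the others.
\end{proof}

\section{Infinite families 1, 2, and 3}\label{infsec}
Here and later we write $G(Y)=[\Sigma^NA,Y]$, with $N\ge2$ and $A$ arbitrary. This is a $\Z_{(p)}$-module, and it has the following properties.
\begin{itemize}
\item A fibration $F\to E\to B$ gives an exact sequence $G(F)\to G(E)\to G(B)$.
\item A self-map of $S^{2i+1}$ of integer degree $D$ induces multiplication by $D$, because the sphere is an $H$-space.
\item If $N\ge2i+2$, then $p^iG(S^{2i+1})=0$, by \cite{CMN} and \cite{Ne}.
\end{itemize}

\begin{thm}\label{SU}
Let $Y$ be a retract of $SU(n+1)$, and let $e=n+\nu(n!)$.

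a. If $N\ge2n+2$, then $p^eG(Y)=0$.

b. If the weight $n$ occurs in $M(Y)$, then $\kappa(Y)=e$.
\end{thm}

Part (a) rests on the following lemma, which holds at all primes.

\begin{lem}\label{alg}
Let $G_0=0$, and for $1\le i\le n$ let
$$G_{i-1}\longrightarrow G_i\stackrel{q_i}{\longrightarrow}S_i$$
be an exact sequence of $\Z_{(p)}$-modules. Let $T$ be an endomorphism of each $G_i$, commuting with the maps $G_{i-1}\to G_i$. Suppose there are homomorphisms $a_i:S_i\to G_i$, distinct integers $\lambda_i$, nonzero integers $D_i$, and integers $b_i\ge0$ such that
$$q_iT=\lambda_iq_i,\qquad Ta_i=\lambda_ia_i,\qquad q_ia_i=D_i,\qquad p^{b_i}S_i=0.$$
Put $L_i(z)=\prod_{j<i}(z-\lambda_j)$ and $U_i(z)=\prod_{j>i}(z-\lambda_j)$. Then $p^eG_n=0$, provided that for every $i$
\begin{equation}\label{cond}
e\ge\nu(D_i)+\nu(U_i(\lambda_i))+\max\bigl(b_i,\nu(L_i(\lambda_i))\bigr).
\end{equation}
\end{lem}
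\begin{proof}
By exactness, $T-\lambda_i$ carries $G_i$ into the image of $G_{i-1}$. Hence $U_i(T)$ carries $G_n$ into the image of $G_i$, and $L_i(T)$ annihilates $G_{i-1}$.

Let $x\in G_n$, and choose $y\in G_i$ mapping to $U_i(T)x$. The element $D_iy-a_iq_iy$ is in the kernel of $q_i$. It therefore comes from $G_{i-1}$ and is annihilated by $L_i(T)$. Since $Ta_i=\lambda_ia_i$, we obtain
\begin{equation}\label{key}
D_iL_i(T)U_i(T)x=L_i(\lambda_i)x_i,
\end{equation}
where $x_i\in G_n$ is the image of $a_iq_iy$. Note that $p^{b_i}x_i=0$.

By (\ref{cond}), $c_i=p^e/(D_iL_i(\lambda_i)U_i(\lambda_i))$ lies in $\Z_{(p)}$. Lagrange interpolation gives the identity $p^e=\sum_ic_iD_iL_i(z)U_i(z)$ in $\Z_{(p)}[z]$. With (\ref{key}) this yields
$$p^ex=\sum_ic_iL_i(\lambda_i)x_i=\sum_i\frac{p^e}{D_iU_i(\lambda_i)}\,x_i.$$
The $i$th coefficient is divisible by $p^{b_i}$, again by (\ref{cond}), and so the sum is $0$.
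\end{proof}

\begin{proof}[Proof of Theorem \ref{SU}]
a. We may assume $Y=SU(n+1)$. Sullivan (\cite{Su}; see also \cite{Wi}) constructed self-maps of the $p$-completed spaces $BSU(i)$ which multiply $H^{2j}$ by $k^j$. They are induced by a Galois automorphism, and so commute up to homotopy with the maps $BSU(i)\to BSU(i+1)$. Thus we get a self-map of each fiber sequence
$$SU(i)\to SU(i+1)\stackrel{q}{\to}S^{2i+1}\to BSU(i)\to BSU(i+1).$$
Denote it by $\psi$ on the groups. On the sphere it has degree $\lambda_i=k^{i+1}$, since the fundamental class transgresses to the Chern class $c_{i+1}$.

By \cite{Bott}, $\pi_{2i+1}(SU(i+1))\approx\Zp$ has a generator $\beta_i$ such that $q\beta_i$ has degree $i!$. As $q_*$ is injective on this group, $\psi\beta_i$ is homotopic to the composite of $\beta_i$ with the self-map of $S^{2i+1}$ of degree $\lambda_i$. Therefore the hypotheses of Lemma \ref{alg} hold with
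$$G_i=G(SU(i+1)),\quad S_i=G(S^{2i+1}),\quad T=\psi_*,\quad a_i=\beta_{i*},\quad D_i=i!,\quad b_i=i.$$

Let $w(s)=\sum_{j=1}^s\nu(k^j-1)$. Then $\nu(L_i(\lambda_i))=w(i-1)$ and $\nu(U_i(\lambda_i))=w(n-i)$. With $u=\lfloor s/(p-1)\rfloor$, (\ref{val}) gives $w(s)=u+\nu(u!)\le2u\le s$. The right side of (\ref{cond}) is thus at most
$$\nu(i!)+(n-i)+i\le n+\nu(n!).$$

b. For $Y=SU(n+1)$ this is Fisher's calculation (\cite{Fi}). We give a proof that passes to summands. The Adams module $M=M(SU(n+1))$ is
$$\widetilde K(\mathbb CP^n;\Zp)=x\Zp[x]/(x^{n+1}),\qquad\psi^jx=(1+x)^j-1.$$
With $\ell=\log(1+x)$, the element $\ell^i$ has weight $i$. The elements $(1+x)^j-1$ span $M$, and $\epsilon_i((1+x)^j-1)=j^i\ell^i/i!$. Since $\ell^n=x^n$, we have $\delta_n=\nu(n!)$.

The coefficient of $x^j$ in $\ell$ has valuation at least $-(j-1)/(p-1)$, so that in $\ell^i$ has valuation at least $-(j-i)/(p-1)$. For $i<n$ it follows that
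$$i+\delta_i\le i+\nu(i!)+\frac{n-i}{p-1}<n+\nu(n!).$$
Passing to the summand $M(Y)$ does not increase any $\delta_i$. It does not change $\delta_n$, because $\epsilon_n$ vanishes on the complementary summand. Now apply Lemma \ref{delta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} in case (1)]
For $SU(n)$, use Theorem \ref{SU} and (\ref{lower}). Now let $m|(p-1)$. By results of Broto--M\o ller and Castellana, stated in \cite[2.1, 2.3]{D}, $X(m,1,n)$ is a retract of $U(mn)$, and hence of $SU(mn)$. Its largest degree is $mn$, so Theorem \ref{SU} applies. The case $n=1$ gives the Sullivan spheres. For $r>1$ the same results give
$$X(m,r,n)\simeq X(m,1,n-1)\times S^{2mn/r-1}.$$
Here $mn/r\le m(n-1)=d$, so the sphere does not affect the answer.

Finally, $(E_7)_5$ is the product of a factor $B(3,11,19,27,35)$ of $SU(18)$ and an $S^{15}$-bundle over $S^{23}$ (\cite[1.1]{BDM}, \cite{DT}). The first factor has exponent $17+\nu_5(17!)=20$ by Theorem \ref{SU}. The second has exponent at most $12$ by Theorem \ref{block}(a) below.
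\end{proof}

Corollary \ref{SUcor} follows by letting $A$ be a sphere, since $\pi_j(SU(n))$ is torsion-free for $j<2n$. At the prime $2$ we have no exact result, but the method still gives a linear bound.

\begin{prop}\label{two}
$\exp_2(SU(n+1))\le4n$.
\end{prop}
\begin{proof}
Repeat the proof of \ref{SU}(a) with $G=\pi_j$, $j\ge2n+2$, and $k=5$. By \cite{Ja} we may take $b_i=2i$. On an odd sphere, a map of degree $D$ sends $x$ to $Dx+\binom D2[\iota,\iota]\circ H(x)$, and $[\iota,\iota]\circ H(x)$ has order at most $2$ (see \cite{Co}). So the map induces multiplication by $D$ if $D\equiv0$ or $1$ mod $4$. This applies to each $\lambda_i$. It applies to $D_i$ once we replace $\beta_i$ by $2\beta_i$ for $i\ge2$, and then $\nu(D_i)\le i$. Now $w(s)=2s+\nu(s!)\le3s$, so the right side of (\ref{cond}) is at most $i+3(n-i)+3i\le4n$.
\end{proof}

\section{Torsion-free individual cases}\label{indsec}
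Let $n_1<\cdots<n_r$ be positive integers, congruent mod $(p-1)$, with $n_r-n_1<p(p-1)$. A \emph{block of type $(n_1,\ldots,n_r)$} is a space $B=B_r$ for which there are fibrations
$$B_{i-1}\to B_i\to S^{2n_i+1},\qquad1\le i\le r,$$
with $B_0$ a point. The module $M(B)$ has a basis $z_1,\ldots,z_r$, corresponding to the spheres, on which $\psi^k$ is lower triangular with diagonal entries $\mu_i=k^{n_i}$. By (\ref{val}),
\begin{equation}\label{one}
\nu(\mu_i-\mu_j)=1\qquad\text{for }i\ne j.
\end{equation}
We call $B$ \emph{linked} if the entries just below the diagonal are units. By \cite{Ad}, such an entry is a unit when the two cells are joined by a nonzero element $\alpha_j$, $j<p$, and in particular when the two cohomology generators are joined by $\cP^1$. The next proposition collects what we need from the literature.

\begin{prop}\label{decomp}
Let $X$ be in case (2). If $X$ is $X_7$, $X_{11}$, or $X_{19}$, it is a product of two spheres of equal dimension. Otherwise it is a product of blocks, one for each residue class of weights mod $(p-1)$. All these blocks are linked, except for one of type $(1,7,13)$ in $(E_7)_7$ and one of type $(1,7,13,19)$ in $(E_8)_7$.
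\end{prop}
\begin{proof}
For the exceptional Lie groups, see \cite{MNT} and \cite[1.1]{BDM}. For $X(m,m,2)$ with $m|(p+1)$, see \cite[2.7]{D}. For the nonmodular individual cases and $(X_{12})_3$, see \cite[3.1]{D}.\footnote{Two rows of \cite[Table 3.2]{D} need emending. In case 27, the sphere is $S^{11}$. In case 30 at $p=19$, the space is $B(3,39)\times B(23,59)$: it splits according to residue classes by \cite{Wi}, and \cite[3.9(b)]{D} shows that $\cP^1$ joins the classes of dimension $23$ and $59$.} The spaces $(X_{29})_5$, $(X_{31})_5$, and $(X_{34})_7$ are blocks by \cite[6.1]{D}, which says that a torsion-free $H$-space of rank at most $p-1$ is built by such fibrations. They are linked by inspection of the matrices in \cite[4.8, 4.18]{D} and the matrix preceding \cite[5.15]{D}.
\end{proof}

\begin{thm}\label{block}
Let $B$ be a block of type $(n_1,\ldots,n_r)$.

a. If $N\ge2n_r+2$, then $p^{n_r+r-1}G(B)=0$.

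b. If $B$ is linked, then $M(B)$ is free of rank $1$ over $\Zp[z]/(P)$, where $z$ acts as $\psi^k$ and $P=\prod(z-\mu_i)$. Moreover, $\kappa(B)=n_r+r-1$.
\end{thm}
\begin{proof}
a. We use induction on $r$ and the argument of \cite[2.2]{Th1}. By \cite[13.4]{To}, $\pi_{2n_r}(S^{2n_i+1})\approx\Z/p$ for $i<r$. Hence $\pi_{2n_r}(B_{r-1})$ has order at most $p^{r-1}$, and there is $\beta:S^{2n_r+1}\to B$ whose composite with the projection $q$ has degree $p^{r-1}$.

For $x\in G(B)$, the element $p^{r-1}x-\beta_*q_*x$ comes from $G(B_{r-1})$. That group is annihilated by $p^{n_r}$, since $r\le p$ gives $n_{r-1}+r-2\le n_r$. Also $p^{n_r}q_*x=0$. Thus $p^{n_r+r-1}x=0$.

b. The element $\prod_{j<i}(\psi^k-\mu_j)z_1$ is a unit multiple of $z_i$ plus a combination of later basis elements. So $z_1$ generates $M(B)$ over $\Zp[z]/(P)$, and freely so, by comparison of ranks. The projection $\epsilon_{n_i}$ is multiplication by
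$$\ell_i(z)=\prod_{j\ne i}\frac{z-\mu_j}{\mu_i-\mu_j}.$$
By (\ref{one}), $\delta_{n_i}=r-1$ for every $i$, and Lemma \ref{delta} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} in case (2)]
A block containing the weight $d-1$ is linked and has rank $c$, so its exponent is $d+c-2$ by Theorem \ref{block}. A block of rank at most $2$ which does not contain this weight has exponent at most $d-1$. In the lists cited for Proposition \ref{decomp}, the only other blocks are the two unlinked ones. Their exponents are at most $15$ and $22$, while $d+c-2$ is $19$ and $32$, respectively.
\end{proof}

Theorem \ref{block}(b) also gives the $v_1$-periodic homotopy groups. For $1<j\le r$, define a $p$-adic unit by
$$c_j=(n_j-n_1)\prod_{i\ne1,j}\frac{n_1-n_i}{n_j-n_i}.$$

\begin{thm}\label{v1}
Suppose the $p$-compact group $X$ is a product of linked blocks. Then $\vp_{2t}(X)\approx\vp_{2t-1}(X)$ is a sum of cyclic groups $\Z/p^{e(t)}$, one for each block. A linked block of type $(n_1,\ldots,n_r)$ has $n_1\ge r-1$, and for it
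\begin{itemize}
\item $e(t)=0$ if $t\not\equiv n_1$ mod $(p-1)$;
\item $e(t)=\min(n_1,r)$ if $t\equiv n_1$ mod $(p-1)$ but $t$ is congruent to no $n_j$ mod $p(p-1)$;
\item if $t\equiv n_j$ mod $p(p-1)$, then
$$e(t)=\begin{cases}
\min\bigl(n_j,\ r+\nu(t-n_j)\bigr)&j=1\text{ or }n_1\ge r\\
\min\bigl(n_j+1,\ n_1+\nu(t-n_j-c_jp^{n_j-n_1})\bigr)&j>1\text{ and }n_1=r-1.
\end{cases}$$
\end{itemize}
\end{thm}
\begin{proof}
Since $\psi^p$ commutes with $\psi^k$, it acts on $M(B)$ as a polynomial $\Theta\in\Zp[z]$ of degree less than $r$. Its eigenvalues show that $\Theta=\sum p^{n_i}\ell_i$. The coefficient of $z^{r-1}$ in $\Theta$ has valuation $n_1-(r-1)$, so $n_1\ge r-1$.

We have $M(B)/\psi^p\approx R=\Zp[z]/(P,\Theta)$. This finite ring is a complete intersection, and hence is isomorphic to its Pontrjagin dual as an $R$-module. The kernel and cokernel of $z-k^t$ on $R$ are therefore isomorphic groups. By Theorem \ref{Bous}, the block contributes $\Z/p^{e(t)}$ in both dimensions, where
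$$e(t)=\min\bigl(\nu(P(k^t)),\nu(\Theta(k^t))\bigr).$$

In the first case of the theorem, $P(k^t)$ is a unit. In the second, $\nu(P(k^t))=r$ and every $\ell_i(k^t)$ is a unit, so $\nu(\Theta(k^t))=n_1$.

In the third case, put $s=\nu(t-n_j)\ge1$, allowing $s=\infty$. Then $\nu(P(k^t))=r+s$, $\ell_j(k^t)\equiv1$ mod $p$, and $\nu(\ell_i(k^t))=s$ for $i\ne j$. If $j=1$, this gives $\nu(\Theta(k^t))=n_1$, as required.

Let $j>1$. For $a\equiv b\equiv n_1$ mod $(p-1)$, the number $k^a-k^b$ is a fixed constant times $a-b$, up to a factor congruent to $1$ mod $p$. So $\ell_1(k^t)=-(t-n_j)/c_j$ up to such a factor, and
$$\Theta(k^t)=up^{n_j}-u'p^{n_1}(t-n_j)/c_j,\qquad u\equiv u'\equiv1\ (p).$$
If $n_1+s\ne n_j$, this has valuation $\min(n_j,n_1+s)$, and both formulas follow. Suppose $n_1+s=n_j$. Then the valuation is at least $n_j$, and it is larger exactly when $t-n_j\equiv c_jp^s$ mod $p^{s+1}$. If $n_1\ge r$, then $r+s\le n_j$ and $e(t)=r+s$. If $n_1=r-1$, then $r+s=n_j+1$, and we obtain the second formula.
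\end{proof}

\begin{tab}\label{modtbl}{\bf The exotic modular cases}
\begin{center}
\begin{tabular}{c|c|c|c|c}
$X$&Type&$c_2,\ldots,c_r$ mod $p$&$\max e(t)$&$\hexp(X)$\\
\hline
$(X_{12})_3$&$(5,7)$&not needed&$7$&$8$\\
$(X_{29})_5$&$(3,7,11,19)$&$4,4,2$&$20$&$22$\\
$(X_{31})_5$&$(7,11,19,23)$&not needed&$23$&$26$\\
$(X_{34})_7$&$(5,11,17,23,29,41)$&$5,4,4,5,3$&$42$&$46$
\end{tabular}
\end{center}
\end{tab}

\begin{rmk}
Special cases of Theorem \ref{v1} appear in \cite{BDM} and \cite{DY}. The values of $c_j$ in the table recover \cite[4.9, 5.15]{D}, and account for the constants found there by computer. For $(X_{31})_5$ our formula differs from \cite[4.19]{D}, where no group has order above $5^{20}$. That statement cannot be right: projection to weight $23$ shows that $\vp_{46}(X_{31})$ has order at least $5^{23}$. Our formula agrees with Davis's calculation \cite[1.1]{Drep} for the factor of $(E_8)_5$ to which $(X_{31})_5$ is equivalent.
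\end{rmk}

\section{3-primary and 5-primary cases with torsion}\label{torsec}
In this section $n=p^2+p-1$ and $N=2n+2$. Thus $N=2d$ for each of the three groups in case (3). We write $B(a,a+2p-2)$ for the $S^a$-bundle over $S^{a+2p-2}$ with attaching map $\alpha_1$. We use the following known facts.
\begin{enumerate}
\item[(i)] Harper (\cite{Ha}) constructed an $H$-space $K_p$ with
$$H^*(K_p;\F_p)=\Lambda(x_3,x_{2p+1})\otimes\F_p[x_{2p+2}]/(x_{2p+2}^p),$$
where $\cP^1x_3=x_{2p+1}$, and $x_{2p+2}$ is the Bockstein of $x_{2p+1}$. At $3$ we have $F_4\simeq K_3\times B(11,15)$, and $E_6$ is the product of $F_4$ and a block of type $(4,8)$; see \cite{BD}.
\item[(ii)] There are a $(2p+1)$-connected space $J$ and fibrations
$$B(3,2p+1)\to K_p\to J,\qquad S^{2p+1}\to\Omega J\to\Omega S^{2n+1}.$$
One takes the stage $J_{p-1}(S^{2p+2})$ of the James construction, the second fibration being Toda's; see \cite{Dtel} and \cite{Th1}. For $p=3$, \cite{BD} uses the Cayley plane.
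\item[(iii)] At $5$ we have $E_8\simeq X_{31}\times W$ (\cite{Wi}, \cite[4.20]{D}), where $H^*(W;\F_5)=H^*(K_5;\F_5)\otimes\Lambda(x_{27},x_{35})$, with $x_3$, $x_{11}$, $x_{12}$ related as in (i). By \cite[1.1]{Th2} there is a fibration
$$\Omega K_5\stackrel{j}{\to}B(27,35)\stackrel{g}{\to}W.$$
\item[(iv)] By \cite[\S3]{Drep}, $K^*(W;\hat\Z_5)$ is the exterior algebra on classes
$$z_1=\frac{u_1+2u_{13}}5,\quad z_{13}=\frac{u_{13}+4u_{17}-6u_{29}}{25},\quad z_{17}=\frac{u_{17}-u_{29}}5,\quad z_{29}=u_{29},$$
where $u_i$ has weight $i$. We identify their span with $M(W)$.
\end{enumerate}

\begin{thm}\label{tors}
a. $p^{n+1}G(K_p)=0$.

b. At $p=5$, $5^{31}G(W)=0$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main} in case (3)]
By Theorem \ref{block}, the blocks in (i) have exponents at most $8$ and $9$, and $(X_{31})_5$ has exponent $26$. So Theorem \ref{tors} gives the upper bounds $12$ and $31$.

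By \cite[1.6]{BD}, $\vp_*(F_4)$ has an element of order $3^{12}$. Hence $\kappa(E_6)\ge\kappa(F_4)\ge12$ by Theorem \ref{Bous}. From (iv), $M(W)$ has $\delta_{29}=2$ and $\delta_i\le2$ for all $i$. Thus $\kappa(W)=31$ by Lemma \ref{delta}.
\end{proof}

The maps to spheres in the proof of Theorem \ref{tors} are defined only on loop spaces, and need not be $H$-maps. The next lemma deals with this. Write $G'(Y)=[\Sigma^{N-1}A,Y]$, so that $G'(\Omega Y)=G(Y)$.

\begin{lem}\label{loop}
Let $h:\Omega Z\to\Omega S^{2n+1}$ be a map with homotopy fiber $F$. Suppose that $p^{n-1}G'(F)=0$, and that the image of $h_*$ on $\pi_{2n}$ contains $p^\delta$ times the generator. Then $p^{n+\delta}G(Z)=0$.
\end{lem}
\begin{proof}
Let $S=S^{2n+1}$. The James splitting gives an isomorphism of abelian groups
$$[\Omega S,\Omega S]=[\Sigma\Omega S,S]\approx\prod_{i\ge1}\pi_{2ni+1}(S),$$
the first coordinate being the degree on the bottom cell. Each $\gamma$ in this group induces an endomorphism $\gamma_*$ of $G(S)$, which depends additively on $\gamma$. Let $[p]$ be the self-map of $S$ of degree $p$. Precomposition with $\Omega[p]$ multiplies $\gamma_*$ by $p$. By naturality of the splitting, it multiplies the coordinate $\gamma_i$ by $p^i$.

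Suppose $\gamma_1=0$. Define $\eta$ by $\eta_1=0$ and $\eta_i=\gamma_i/(p^{i-1}-1)$ for $i\ge2$. Then $p\gamma=\eta\circ\Omega[p]-p\eta$, and so $p\gamma_*=0$.

Choose $\beta:S\to Z$ such that $h\circ\Omega\beta$ has degree $p^\delta$ on the bottom cell. The preceding paragraph shows that $p(h_*\beta_*-p^\delta)=0$. For $x\in G(Z)$, put $y=p^\delta x-\beta_*h_*x$. Then $h_*(py)=0$, so $py$ comes from $G'(F)$, and $p^ny=0$. Since $p^nh_*x=0$, we conclude that $p^{n+\delta}x=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tors}]
a. Let $B=B(3,2p+1)$, and let $h$ be the composite $\Omega K_p\to\Omega J\to\Omega S^{2n+1}$. By (ii), its fiber $F$ is also the fiber of the composite
$$a:S^{2p+1}\to\Omega J\to B.$$
The map $K_p\to K(\Zp,3)$ is an isomorphism in mod $p$ cohomology through dimension $2p^2$, so
\begin{equation}\label{gap}
\pi_i(K_p)=0\qquad\text{for }3<i<2p^2.
\end{equation}
In particular $\pi_{2p+1}(K_p)=0$, and hence $a$ generates $\pi_{2p+1}(B)$. Its composite with $B\to S^{2p+1}$ then has degree $p$ times a unit. This gives a fibration $\Omega S^3\to F\to S^{2p+1}\{p\}$, whose base is the fiber of the map of degree $p$. Exactness shows that $p^2$ annihilates $G'$ of the base, and so $p^3G'(F)=0$.

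Next we show that $|\pi_{2n-1}(F)|\le p$. Let $\widetilde B$ be the $3$-connected cover of $B$. In the Serre spectral sequence of $K(\Zp,2)\to\widetilde B\to B$, the fundamental class of the fiber transgresses to $x_3$, and its $p$th power to $x_{2p+1}$. Thus, additively,
$$H^*(\widetilde B;\F_p)\approx\Lambda(y_{2p+1},y_{2p^2+1})\otimes\F_p[y_{2p^2}].$$
The map $a$ lifts to the bottom cell of $\widetilde B$, and the other cells have dimension $2p^2$, $2p^2+1$, or at least $2n+3$. By the Blakers--Massey theorem,
$$\pi_{2n-1}(F)\approx\pi_{2n}(\widetilde B,S^{2p+1})\approx\pi_{2n}(S^{2p^2}\cup e^{2p^2+1}).$$
The stable stems involved are $2p-2$ and $2p-3$, which are $0$ and $\Z/p$. This proves the claim. It follows that there is $\omega\in\pi_{2n}(\Omega K_p)$ with $h_*\omega$ equal to $p$ times the generator. Now apply Lemma \ref{loop} with $\delta=1$.

b. Here $n=29$. Let $\partial:\Omega W\to\Omega K_5$ be the connecting map of the fibration in (iii), and let $F'$ be the fiber of $h\partial$. There is a fibration $\Omega B(27,35)\to F'\to F$. By part (a) and Theorem \ref{block}, $5^{18+3}G'(F')=0$. Lemma \ref{xi} below shows that $j_*(5\omega)=0$, so $5\omega$ is in the image of $\partial_*$. Hence Lemma \ref{loop} applies to $h\partial$ with $\delta=2$.
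\end{proof}

\begin{lem}\label{xi}
If $\xi\in\pi_{58}(B(27,35))$ satisfies $g_*\xi=0$, then $5\xi=0$.
\end{lem}
\begin{proof}
We first show that some $z\in M(W)$ restricts, under $g$, to a generator of $K^1(S^{27};\hat\Z_5)$. The map $W\to K(\hat\Z_5,3)$ is an isomorphism in mod $5$ cohomology below dimension $27$. In dimension $27$ it is injective, with cokernel generated by $x_{27}$. Hence its fiber is $26$-connected, and $x_{27}$ is nonzero on $\pi_{27}(W)$. By (\ref{gap}), $g$ is surjective on $\pi_{27}$, so $x_{27}$ restricts nontrivially to $S^{27}$.

In the Atiyah--Hirzebruch spectral sequence for the Morava $K$-theory $K(1)^*(W)$, the first differential is given by the Milnor operation $Q_1$. We have $Q_1x_3=\pm x_{12}$, and $Q_1$ vanishes on $x_{11}$, $x_{12}$, and $x_{35}$ for dimensional reasons. The class $Q_1x_{27}$ is a multiple of $x_{12}^3$, and becomes $0$ when we alter $x_{27}$ by a multiple of $x_3x_{12}^2$. The $Q_1$-homology is then $\Lambda(x_3x_{12}^4,x_{11},x_{27},x_{35})$. Its dimension is $16$, the rank of $K^*(W)$, so there are no further differentials. Thus $x_{27}$ survives, and $K^1(W;\hat\Z_5)\to K^1(S^{27};\hat\Z_5)$ is onto. Since products restrict to $0$, the required $z$ exists.

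The groups $\pi_{58}(S^{27})$ and $\pi_{58}(S^{35})$ are both $\Z/5$, the latter generated by $\alpha_3$. If $5\xi\ne0$, then $\xi$ projects to a unit multiple of $\alpha_3$. The top cell of $B(27,35)$ has dimension $62$, so we may form
$$C=S^{27}\cup_{\alpha_1}e^{35}\cup_\xi e^{59}.$$
Since $g_*\xi=0$, there is a map $f:C\to W$ agreeing with $g$ on the $35$-skeleton. By \cite{Ad}, the matrix of $\psi^2$ on $K^1(C;\hat\Z_5)$ has units just below the diagonal, and its diagonal entries are $2$ mod $5$. Therefore $(\psi^2-2)^2f^*z$ is not divisible by $5$.

On the other hand, let $M=M(W)$. By (iv), modulo $5M$ the operator $\psi^2-2$ annihilates $z_{29}$, sends $z_1$ and $z_{17}$ to multiples of $z_{29}$, and sends $z_{13}$ into the span of $z_{17}$ and $z_{29}$. So $(\psi^2-2)^2z\in5M+\hat\Z_5z_{29}$. Also by (iv),
$$u_1=5z_1-50z_{13}+40z_{17}-4z_{29}.$$
The weight $1$ does not occur in $K^1(C;\hat\Z_5)$, so $f^*u_1=0$, and hence $f^*z_{29}$ is divisible by $5$. Then so is $(\psi^2-2)^2f^*z$, a contradiction.
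\end{proof}

\begin{rmk}
To treat $(E_7)_3$ or $(E_8)_3$ in this way, one would first need a map of degree $1$ to the top sphere, after looping. We have not constructed one. For $E_7$ it would follow from Mimura's conjecture that $E_7/F_4$ is spherically resolved at $3$; see \cite[\S4]{DE7}.
\end{rmk}

\end{document}
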